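\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\bar{\mathbf n}}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
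\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Depth and root numbers for symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an unramified symplectic or special orthogonal group over a $p$-adic field, where
$p=2$ is allowed. We determine the depth of every irreducible representation of $G$ from its
Langlands parameter. For $\SO_{2n+1}$ the two depths are always equal. For $\Sp_{2n}$ and
$\SO_{2n}$ they can differ when $p=2$, and we give an exact formula in terms of twisted root
numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$ and let $G$ be a reductive group over $F$ for which the
local Langlands correspondence is known. An irreducible smooth representation $\pi$ of $G$ and
its Langlands parameter $\phi$ each have a depth. The number $d(\pi)$ is the least $r\geq 0$ for
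which some Moy--Prasad group $G_{y,r+}$ fixes a nonzero vector of $\pi$ \cite{MP1,MP2}. The
number $d(\phi)$ is the least $r\geq 0$ such that $\phi$ kills all ramification groups of upper
index $>r$. One would like to know when
\begin{equation}\label{eq:D}
d(\pi)=d(\phi),
\end{equation}
and how to recover $d(\pi)$ from $\phi$ when \eqref{eq:D} fails.

Aubert, Baum, Plymen and Solleveld \cite{ABPS} proved \eqref{eq:D} for $\GL_n(F)$ and its inner
forms. Their idea is to read off the depth, on both sides, from an $\epsilon$-factor. They also
showed that \eqref{eq:D} fails for $\SL_2(\Q_2)$.

For quasi-split symplectic and orthogonal groups and large $p$, Ganapathy and Varma \cite{GaVa}
proved $d(\pi)\leq d(\phi)$, and Oi \cite{Oi} proved that $d(\phi)$ is the largest depth in the
L-packet. For $\Sp_{2n}$ and odd $p$, Blondel, Henniart and Stevens \cite{BHS} determined the
restriction to wild inertia of the parameter of a supercuspidal representation. These works use
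the Cayley transform or the theory of types for classical groups, and both tools need $p\neq 2$.

For $p=2$ the parameters of the simple supercuspidal representations were determined in
\cite{HeOi,AHKO}. Those of $\Sp_{2n}$ violate \eqref{eq:D} for every $n$. A conjecture of Chen,
DeBacker and Tsai \cite{CDT} predicts, for all tamely ramified groups, that $d(\phi)\leq d(\pi)$,
with equality if the denominator of $d(\pi)$ is prime to $p$. As far as we know, no formula for
$d(\pi)$ had been proposed for dyadic classical groups.
\vspace{2mm}

We solve the problem, for all $p$ and all $\pi$, for the following groups:
\begin{itemize}
\item[(B)] the split group $\SO_{2n+1}(F)$;
\item[(C)] the group $\Sp_{2n}(F)$;
\item[(D)] a quasi-split $\SO_{2n}(F)$ which splits over an unramified extension, other than
the split torus $\SO_2(F)$.
\end{itemize}
The case of interest is $p=2$, but the proofs cover all $p$. In type B we show that \eqref{eq:D}
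always holds (Theorem \ref{thm:B}). In types C and D the parameter $\phi$ is an orthogonal
representation. For every irreducible symplectic representation $\tau$ of the Weil group there is
a sign $W(\phi,\tau)$, the normalized root number of $\phi\otimes\tau$. We prove (Theorem
\ref{thm:CD}) that
\begin{equation}\label{eq:main}
d(\pi)=\max\big(\{d(\phi)\}\cup\{d(\tau) : W(\phi,\tau)=-1\}\big).
\end{equation}
It suffices to use $\tau$ of dimension at most $2n$. Moreover \eqref{eq:D} can fail only if $p=2$
and $2h\,d(\pi)$ is an odd integer for some $h\in\{1,\dots,n\}$. So for these groups the depth is
constant on L-packets, and the above prediction of \cite{CDT} holds. We do not treat unitary
groups, ramified orthogonal groups or groups that are not quasi-split.

As in \cite{ABPS} we find the depth in an $\epsilon$-factor. Here it must be twisted by
representations of $\GL_k(F)$, and its sign is needed as well as its conductor. The steps are as
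follows.
\begin{itemize}
\item In types C and D, the factor $\epsilon(0,\phi\otimes\tau)$ is given by the residue of an
intertwining operator. If $d(\tau)$ is larger than $d(\pi)$ or close to it, we reduce that
residue to a Gauss sum built from a Moy--Prasad type of $\pi$.
\item The absolute value of the Gauss sum shows that \eqref{eq:D} holds unless the type acts
nilpotently on the standard representation. In the remaining case we find a $\tau$ of depth
$d(\pi)$ for which the sign changes.
\item In type B an upper bound for the Plancherel measure bounds the conductor of
$\phi\otimes\tau$. This gives $d(\phi)\leq d(\pi)$.
\item We count the discrete series of type B with $d(\pi)\leq r$ and those with $d(\phi)\leq r$.
Both counts are rational functions of the size of the residue field. They agree for large $p$ by
\cite{GaVa} and the previous step, hence for all $p$.
\end{itemize}

The integral from which we start is that of Shahidi and Goldberg--Shahidi \cite{Sha,GoSh}.
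Stability of local factors under highly ramified twists is a classical theme, see
\cite{DeHe,CPS}; what we need is the exact threshold. Counting representations of bounded
ramification goes back to the numerical correspondence \cite{Hen}, and our alternating sums over
the building come from \cite{ScSt,BKV}.

\section{The local Langlands correspondence for $\Sp_{2n}(F)$ and $\SO_{2n}(F)$}

\subsection{The statement of the correspondence} \

The first three subsections apply to all three types. We write $\mf o$, $\mf p=\varpi\mf o$,
$k_F$ and $\val$ for the ring of integers, its maximal ideal, the residue field and the
valuation of $F$, and $q=|k_F|$.

Let $V$ be the standard representation of $G$. Its bilinear form has a matrix $J=H+\eta H^\top$.
In type C we have $\eta=-1$. In types B and D we have $\eta=1$, and the quadratic form is
$e\mapsto e^\top He$. We view a Langlands parameter as a representation $\phi$ of
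$\mathbf W_F\times\SL_2(\C)$. It is symplectic of dimension $2n$ in type B. In types C and D it
is orthogonal, of dimension $2n+1$ and $2n$ respectively, with unramified determinant.

We identify a supercuspidal representation $\tau$ of $\GL_k(F)$ with its parameter. Both have the
same depth \cite{ABPS}. Put $X=F^k$, and let $G'$ be the group of the same type as $G$ attached to
$X\oplus V\oplus X^*$, with the form $e_1^\top e_3'+e_2^\top Je_2'+\eta e_3^\top e_1'$. The
stabilizer $P$ of $X$ has the Levi factor
$\{\mathrm{diag}(a,g,a^{-\top})\}\cong\GL_k(F)\times G$. Its unipotent radical $U$ and the
opposite group $\bar U$ consist of the matrices
\[
\bn(x',Y')=\begin{pmatrix}1&-x'^\top J^\top&Y'\\0&1&x'\\0&0&1\end{pmatrix},\qquad
\bm(x,Y)=\begin{pmatrix}1&0&0\\x&1&0\\Y&-x^\top J&1\end{pmatrix},
\]
where $Y+x^\top Hx\in\mf z$ and $Y'+x'^\top H^\top x'\in\mf z'$. Here
\[
\mf z=\{D\in\Hom(X,X^*):D^\top=-\eta D\},\quad
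\mf z'=\{C\in\Hom(X^*,X):C^\top=-\eta C\}.
\]
Let $|\det a|^{2\kappa}$ be the modulus character of $P$. We realize the representation induced
from $\tau|\det|^s\otimes\pi$ on functions $\Phi$ on $G'$ that are equivariant under $P$ on the
right. The standard intertwining operator is
$(\mc J(s)\Phi)(g)=\int_{\bar U}\Phi(g\bm)\,d\bm$. If $k$ is even, $G'$ contains
$w:(e_1,e_2,e_3)\mapsto(\eta e_3,e_2,e_1)$, and we put
\[
\mc M_s(\Phi)=\int_U\Phi(\bn w)\,d\bn=(\mc J(s)\Phi)(w).
\]
The integral points of $U$ and $\bar U$, for a Chevalley basis, get volume 1. All
$\epsilon$-factors are taken with an additive character of conductor $\mf o$. Let $\tau^{(2)}$ be
$\Sym^2\tau$ in type B and $\wedge^2\tau$ otherwise, and put
\[
\gamma(s,\pi)=\epsilon(s,\phi\otimes\tau)\,\epsilon(2s,\tau^{(2)})\,
\frac{L(1+s,\phi\otimes\tau)\,L(1+2s,\tau^{(2)})}{L(s,\phi\otimes\tau)\,L(2s,\tau^{(2)})}.
\]

\begin{thm}[Arthur]\label{thm:Art}
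The correspondence $\pi\mapsto\phi$ has the following properties.
\begin{enumerate}[\rm(a)]
\item Every $\pi$ is a subquotient of a representation induced from an irreducible representation
$\rho\otimes\pi_1$ of a Levi subgroup $\GL_m(F)\times G_1$, such that $\pi_1$ is square-integrable
and $\phi=\phi_\rho\oplus\phi_1\oplus\phi_\rho^\vee$. Here $m=0$ and $G_1=1$ are allowed.
\item Let $\pi$ be tempered and $\tau$ unitary. Then $\gamma(s,\pi)\mc J(s)$ is holomorphic at
$s=0$. If $\gamma(0,\pi)\neq0$, the composition of $\mc J(0)$ with the standard operator in the
opposite direction is the scalar $|\gamma(0,\pi)|^{-2}$.
\item Let $G$ have type C or D, let $\pi$ be tempered and let $\tau$ be symplectic. Fix a unitary
operator $\mc A$ with $\mc A\tau(a)=\tau(a^{-\top})\mc A$. There is a constant $c\neq0$,
independent of $\pi$, such that for every holomorphic section $\Phi_s$
\[
\lim_{s\to0}\gamma(s,\pi)\mc M_s(\Phi_s)=c\,(\mc A\otimes1)\Phi_0(1).
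\]
\end{enumerate}
\end{thm}

See \cite[Theorem 1.5.1, Proposition 2.3.1, Theorem 2.4.1]{Art} and \cite[\S1]{AGIKMS}. Part (c)
is the local intertwining relation. Since $\tau$ is symplectic, $w$ comes from an element of a
connected subgroup $\Sp_2(\C)$ of the centralizer of $\tau\oplus\phi\oplus\tau$, so the normalized
operator is the identity. Since $k$ is even, Arthur's representative differs from $w$ only by an
element of $\GL_k(F)$. The results of \cite{Art} depend on \cite{AGIKMS} and on the twisted
weighted fundamental lemma, for which see \cite{Hal}.

If $k$ is even and $Y$ is invertible, then $\bm(x,Y)=\bn(xY^{-1},Y^{-1})\,w\,\mathbf p$, where
$\mathbf p\in P$ has Levi component $(Y,\,1+xY^{-1}x^\top J)$. As in \cite{GoSh}, for $\Phi$
supported in $\bar UP$ and $\mathrm{Re}(s)$ large this gives the absolutely convergent integral
\begin{equation}\label{eq:GS}
\mc M_s(\Phi)=\int_{\bar U}|\det Y|^{s-\kappa}\,
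\big(\tau(Y)\otimes\pi(1+xY^{-1}x^\top J)\big)\Phi(\bm(x,Y))\,d\bm
\end{equation}
for a Haar measure that does not depend on $s$, $\tau$ or $\pi$.

\subsection{Depth and root numbers for Langlands parameters} \

Every irreducible constituent $\rho$ of $\phi|_{\mathbf W_F}$ contributes the \emph{slope}
$d(\rho)$ with multiplicity $\dim\rho$. Let $s_1,s_2,\dots$ be the slopes of $\phi$, so that
$d(\phi)=\max s_i$. Let $\tau$ be irreducible of dimension $k$ and depth $t>0$, and assume that
$t$ is not a slope of $\phi$. Then the slopes of $\phi\otimes\tau$ are the numbers
$\max(t,s_i)$, each repeated $k$ times. Hence $L(s,\phi\otimes\tau)=1$, and the Artin conductor is
\begin{equation}\label{eq:cond}
a(\phi\otimes\tau)=k\sum\nolimits_i\big(1+\max(t,s_i)\big).
\end{equation}

\begin{defn}
Let $\phi$ be orthogonal with unramified determinant. Let $\phi^\circ$ be the sum of $\det\phi$
and $\dim\phi-1$ trivial characters. For an irreducible symplectic representation $\tau$ of
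$\mathbf W_F$ we put
\[
W(\phi,\tau)=\epsilon(\tfrac12,\phi\otimes\tau)\big/\epsilon(\tfrac12,\phi^\circ\otimes\tau).
\]
For $\phi=0$ we put $W(\phi,\tau)=1$.
\end{defn}

Both factors belong to symplectic representations, so $W(\phi,\tau)=\pm1$. From
$\epsilon(\frac12,\rho\oplus\rho^\vee)=\det\rho(-1)$, $\det\tau=1$ and the evenness of $k$ we get
\begin{equation}\label{eq:hyp}
W(\phi_\rho\oplus\phi_1\oplus\phi_\rho^\vee,\tau)=W(\phi_1,\tau).
\end{equation}

\subsection{The depth of representations} \

By a norm on a finite-dimensional $F$-vector space we mean an additive norm. It has a splitting
basis $(e_i)$, that is, $\val(\sum c_ie_i)=\min(\val c_i+\val e_i)$. We write $\val$ for all
norms, including those induced on duals and on spaces of linear maps. An isomorphism $g$ is a
\emph{homothety} if $\val g^{-1}=-\val g$. A normed space $E$ has an associated graded space
$\gr E$, which is free of rank $\dim E$ over $\gr F=k_F[\varpi^{\pm1}]$.

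Fix a character $\psi$ of $F$ which is trivial on $\mf p$ and nontrivial on $\mf o$. With respect
to $\psi$, the annihilator of the lattice $\{\val\geq c\}$ is the lattice $\{\val>-c\}$ in the
dual space.

A point $y$ of the building of $G$ gives a norm on $V$ \cite{BrTi}. We have
$G_{y,c}=\{g\in G:\val(g-1)\geq c\}$ for $c>0$, as one sees from the root groups over an
unramified splitting field. Taking $H$ triangular in a splitting basis, we get $\val H\geq0$. In
types C and D the map $J:V\to V^*$ is a homothety of valuation 0. This last property fails in type
B when $p=2$, which is why that type needs a different proof.

Let $r=d(\pi)$ and choose $y$ such that $G_{y,r+}$ fixes a nonzero vector. The map $g\mapsto g-1$
embeds $G_{y,(r/2)+}/G_{y,r+}$ in the additive group $\End(V)/\{\val>r\}$. So there are a vector
$v\neq0$ and $Z\in\End(V)$ with $\val Z\geq-r$ such that
\begin{equation}\label{eq:v}
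\pi(g)v=\psi(\tr Z(g-1))\,v\qquad\text{if }\val(g-1)>r/2.
\end{equation}
If $r=0$ we take $Z=0$. We put $\Xi=JZ-Z^\top J$.

\begin{lem}\label{lem:type}
Let $\tau$ be a unitary supercuspidal representation of $\GL_k(F)$ of depth $t>0$. There are a norm
on $X$, a homothety $\beta\in\End(X)$ of valuation $-t$ and a unit vector $u$ such that
\begin{equation}\label{eq:u}
\tau(a)u=\psi(\tr\beta(a-1))\,u\qquad\text{if }\val(a-1)>t/2.
\end{equation}
If $\tau$ is self-dual, we can arrange that $f(Y):=(\tau(Y)u,\mc Au)$ vanishes unless
$Y:X\to X^*$ is a homothety.
\end{lem}
\begin{proof}
By \cite[Chapters 6 and 8]{BuKu}, $\tau$ is compactly induced from an extended maximal simple type
$(\mathbf J,\Lambda)$. This type occurs once in $\tau$ and is unique up to conjugacy. It is built
on an element $\beta$ and on the unique principal order normalized by $\mathbf J$. Give $X$ the
norm of that order with equally spaced values. Then $\mathbf J$ consists of homotheties, and every
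$u$ in the space $E$ of $\Lambda$ satisfies \eqref{eq:u}.

If $\tau$ is self-dual, $\mc AE$ carries the transform of the type under $a\mapsto a^{-\top}$,
which belongs to the dual norm. By uniqueness $\mc AE=\tau(Y_1)E$ for a homothety $Y_1:X\to X^*$.
So $f$ is supported on $Y_1\mathbf J$.
\end{proof}

\begin{lem}\label{lem:comm}
Let $T\geq\max(r,t)$ and suppose that
\[
\min(2\val x,\val Y)+\min(2\val x',\val Y')>T.
\]
Then $\bn(x',Y')\,\bm(x,Y)=\bm\big((x+x'Y)a^{-1},Ya^{-1}\big)\,\mathbf p$, where $\mathbf p\in P$
has Levi component $(a,g)$ with $\val(a-1)>T/2$. The element $\mathbf p$ acts on $u\otimes v$ by
$\psi(B(x,x'))$, where
\[
B(x,x')=\eta\tr\big(x'^\top(\Xi x-Jx\beta)\big).
\]
\end{lem}
\begin{proof}
Put $x_1=(x+x'Y)a^{-1}$. Comparing the first two columns gives the decomposition, with
\[
a=1-x'^\top J^\top x+Y'Y,\qquad g=1-x'x^\top J+x_1(x'^\top J^\top+Y'x^\top J).
\]
Modulo terms of valuation $>T$ we have $a-1\equiv-x'^\top J^\top x$ and
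$g-1\equiv xx'^\top J^\top-x'x^\top J$. Both have valuation $>T/2$, so \eqref{eq:v} and
\eqref{eq:u} apply.
\end{proof}

\subsection{Symplectic supercuspidal representations of $\GL_k(F)$} \

\begin{defn}
An element $\beta\in\End(X)$ of valuation $-t<0$ is \emph{admissible} if:
\begin{itemize}
\item $K=F[\beta]$ is a field of degree $k$, and $K^\times$ acts on $X$ by homotheties;
\item $\beta$ is minimal, that is, its leading term generates $\gr K$ over $\gr F$;
\item $K/F$ has an automorphism $\sigma$ with $\sigma\beta=-\beta$.
\end{itemize}
We then put $K_0=F[\beta^2]$, and $\omega$ denotes the quadratic character of $K_0^\times$ attached
to $K/K_0$.
\end{defn}

For example, $\beta^k=\varpi^{-a}$ with $k$ even and $a>0$ prime to $k$ defines an admissible
element. The numbers $t=a/k$ obtained in this way are dense in $\R_{>0}$.

For $C\in\mf z'$ let $\ell_C$ be the functional $D\mapsto\tr(\beta CD)$ on $\mf z$. Put
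\[
\mc S=\{C\in\mf z':\ell_C=0\}=\{C\in\mf z':(\beta C)^\top=\eta\beta C\}.
\]

\begin{lem}\label{lem:S}
Let $\beta$ be admissible.
\begin{enumerate}[\rm(a)]
\item The space $\mc S$ has dimension $k/2$ and its nonzero elements are homotheties. For every
$C\in\mf z'$ there is $C_1\in\mc S$ with $\val(C-C_1)\geq\val\ell_C+t$.
\item There is a symplectic supercuspidal representation $\tau$ of depth $t$ for which Lemma
\ref{lem:type} holds with this $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) View $C$ as a bilinear form on $X^*$, and identify $X^*$ with $K$ by means of $\beta^\top$.
Then $\mc S$ consists of the forms $\tr_{K/F}(c\lambda\,\sigma\mu)$ with $\sigma c=-\eta c$. This
proves the first sentence.

The map $C\mapsto\ell_C$ induces a graded map of degree $-t$. We claim that its kernel is
$\gr\mc S$. Let $\bar C$ lie in the kernel. If $\eta=1$, then $\bar C$ is alternating and
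$\bar\beta\bar C$ is symmetric. If $\eta=-1$, then $\bar C$ is symmetric and $\bar\beta\bar C$ is
alternating. Let $\langle\,,\rangle$ be the alternating one of these two forms and put
$b=\bar\beta^{\eta}$. Then $\langle b\lambda,\mu\rangle=-\langle\lambda,b\mu\rangle$. By
minimality the form is determined by the functional $\langle\,\cdot\,,1\rangle$ on $\gr K$. This
functional kills the even powers of $b$, since
$\langle b^{2i},1\rangle=\pm\langle b^i,b^i\rangle=0$. Their span has rank at least $k/2$. So the
kernel has rank at most $k/2$, which proves the claim.

Now choose $C_1\in\mc S$ closest to $C$. If $C\neq C_1$, the leading term of $C-C_1$ is not in
$\gr\mc S$, so $\val\ell_C=\val(C-C_1)-t$.

(b) Take $\eta=1$ and $V=0$, so that $\kappa=(k-1)/2$. Let $\mc U=\{a:\val(a-1)>t/2\}$. As
$\tr\beta=0$, the character $\psi(\tr\beta(a-1))$ of $\mc U$ extends to a character $\chi$ of
$F^\times\mc U$ which is trivial on $F^\times$. The representation compactly induced from $\chi$
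is a finite direct sum of supercuspidal representations of depth $t$, each with a simple type built
on $\beta$ \cite{Car,BuKu}.

Choose $0\neq C\in\mc S$. Define $f_0(C^{-1}a)=\chi(a)$ for $a\in F^\times\mc U$, and $f_0=0$
elsewhere. This function is a sum of matrix coefficients of the above representations. Since
$\ell_C=0$, it equals 1 at all alternating matrices in its support. Hence one of these
representations $\tau$ has a matrix coefficient $f_1$ with
\[
\int_{Y\in\mf z,\ 0\leq\val Y<1}|\det Y|^{-\kappa}f_1(Y)\,dY\neq0 .
\]
The integral of $|\det Y|^{s-\kappa}f_1(Y)$ over $\val Y\geq0$ is $(1-q^{-ks})^{-1}$ times the
integral over $0\leq\val Y<1$. By \eqref{eq:GS}, $\mc M_s$ has a pole at $s=0$. By Theorem
\ref{thm:Art}(b) so does $L(2s,\wedge^2\tau)$, and $\tau$ is symplectic. This is Shahidi's
criterion \cite{Sha}.
\end{proof}

\subsection{Twisted $\epsilon$-factors of representations of $G$} \

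In this subsection and the next, $G\neq1$ has type C or D and $\pi$ is tempered of depth $r$. We
choose $y,v,Z$ as in \eqref{eq:v}, with $v$ a unit vector, and put $A=J^{-1}\Xi$. Then
$\val A\geq-r$. Let $\pi^\circ$ be an unramified representation with parameter $\phi^\circ$. It is
tempered and has Iwahori-fixed vectors, so for $\pi^\circ$ we may use the same $y$ and $Z=0$.

Let $\tau$ be symplectic of depth $t>0$, with $\beta,u,f$ as in Lemma \ref{lem:type}. Define an
endomorphism of $\Hom(X,V)$ by $\mc Lx=x\beta-Ax$, and put $T=\max(r,t)$. We will assume that there
is a number $\delta$ with
\begin{equation}\label{eq:H}
0\leq\delta<T/6,\qquad t\geq T-\delta,\qquad \val(\mc Lx)\leq\val x-T+\delta\ \text{ for all }x.
\end{equation}
Then \eqref{eq:H} also holds for $Z=0$, with the same $T$ and $\delta$. For a homothety
$C\in\mf z'$ define
\begin{gather*}
\mc Q_C(x)=\tr(Cx^\top JZx)-\tr(\beta Cx^\top Hx),\\
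\mf X_C=\{x:2\val x\geq T-2\delta-\val C\},\qquad
\Gamma_Z(C)=\int_{\mf X_C}\psi(\mc Q_C(x))\,dx .
\end{gather*}
For a compact open $\Omega\subset\bar U$, let $\Phi_\Omega$ be the section supported on $\Omega P$
which equals $u\otimes v$ on $\Omega$. Taking $\Omega=\{\val x\geq0,\val Y\geq0\}$, put
\[
I(s,\pi)=\big(\mc M_s(\Phi_\Omega),\mc Au\otimes v\big).
\]
Suppose that $t$ is not a slope of $\phi$ and that $I(s,\pi)=\lambda I(s,\pi^\circ)$ for a constant
$\lambda$. Then Theorem \ref{thm:Art}(c) and \eqref{eq:cond} give
\begin{equation}\label{eq:lambda}
\lambda^{-1}=\frac{\epsilon(0,\phi\otimes\tau)}{\epsilon(0,\phi^\circ\otimes\tau)}
=W(\phi,\tau)\,q^{\frac k2\sum_i\max(s_i-t,0)} .
\end{equation}

\begin{prop}\label{prop:loc}
Assume \eqref{eq:H}. For $\mathrm{Re}(s)$ large,
\[
I(s,\pi)=\int_{Y_0\in\mf z,\ \val Y_0\geq0}|\det Y_0|^{s-\kappa}f(Y_0)\,\Gamma_Z(Y_0^{-1})\,dY_0 .
\]
The same holds for $\pi^\circ$, with $\Gamma_0$ in place of $\Gamma_Z$.
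\end{prop}
\begin{proof}
Consider a compact open set $\mc O=\{\val x=\xi,\ \val Y=\upsilon\}$ in $\bar U$ with
$2\xi<\upsilon+T-2\delta$. We claim that $\mc M_s(\Phi_{\mc O})=0$. Put $\xi'=T-\delta-\xi$ and let
$U_1\subset U$ be the compact group $\{\val x'\geq\xi',\ \val Y'\geq2\xi'\}$. We have
\[
2\xi+2\xi'>T,\qquad \upsilon+2\xi'>T,\qquad \xi'+\upsilon>\xi .
\]
By the first two inequalities Lemma \ref{lem:comm} applies to $U_1\times\mc O$. The third then
shows that $U_1$ preserves $\mc OP$. So on $\mc O$, left translation by $\bn(x',Y')^{-1}$
multiplies $\Phi_{\mc O}$ by
\[
\psi(-B(x,x'))=\psi\big(\eta\tr(x'^\top J\mc Lx)\big).
\]
For each $x$ this is a nontrivial character of $U_1$, because $\val(J\mc Lx)\leq-\xi'$ by
\eqref{eq:H}. Hence the average of $\Phi_{\mc O}$ over $U_1$ is zero. As $\mc M_s$ is
$U$-invariant, the claim follows.

Thus in \eqref{eq:GS} we may restrict to $\val Y\geq0$ and $2\val x\geq\val Y+T-2\delta$. By Lemma
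\ref{lem:type} we may also assume that $Y$ is a homothety. Put $Y_0=Y+x^\top Hx\in\mf z$ and
$C=Y_0^{-1}$. Then $Y=Y_0(1-Cx^\top Hx)$, and both $Cx^\top Hx$ and $xY^{-1}x^\top J$ have
valuation at least $T-2\delta>T/2$. Replacing $Y^{-1}$ by $C$ in the latter changes it by a term
of valuation $>T$. Now \eqref{eq:v} and \eqref{eq:u} give
\[
f(Y)\,\big(\pi(1+xY^{-1}x^\top J)v,v\big)=f(Y_0)\,\psi(\mc Q_C(x)).
\]
Integration over $x$ yields the formula.
\end{proof}

\begin{cor}\label{cor:stab}
We have $d(\phi)\leq r$, and $W(\phi,\tau)=1$ whenever $d(\tau)>r$.
\end{cor}
\begin{proof}
If $t>r$, then \eqref{eq:H} holds with $\delta=0$, and $\tr(Cx^\top JZx)\in\mf p$ on $\mf X_C$.
Hence $I(s,\pi)=I(s,\pi^\circ)$. If $d(\phi)>r$, Lemma \ref{lem:S}(b) provides a $\tau$ with
$r<t<d(\phi)$ such that $t$ is not a slope of $\phi$. This contradicts \eqref{eq:lambda} with
$\lambda=1$. So $d(\phi)\leq r$, and then \eqref{eq:lambda} applies to every $\tau$ with $t>r$.
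\end{proof}

For admissible $\beta$ put $R(\beta)=\det(1-\beta^{-1}A)$, computed on $V\otimes K$. As $A$ is
skew-adjoint for $J$, we have $R(\beta)\in K_0$.

\begin{lem}\label{lem:Gauss}
Let $\beta$ be admissible, assume \eqref{eq:H} and let $0\neq C\in\mc S$. Then $\Gamma_0(C)\neq0$
and
\[
\Gamma_Z(C)=\omega(R(\beta))\,|R(\beta)|_K^{-1/2}\,\Gamma_0(C).
\]
\end{lem}
\begin{proof}
The symmetries of $C$ and $\beta C$ give $\mc Q_C(x)=-\frac12\tr(Cx^\top J\mc Lx)$, with polar form
$\langle x_1,x_2\rangle=-\tr(Cx_1^\top J\mc Lx_2)$. Write $\mf X_C=\{\val x\geq\xi\}$. An element
$x$ of the dual lattice satisfies $\val(\mc Lx)>-\xi-\val C$, hence $\val x>\xi+\delta$ by
\eqref{eq:H}. So $x\in\mf X_C$, and the definition of $\mc Q_C$ shows that $\mc Q_C(x)\in\mf p$.
By \cite{Wei}, $\Gamma_Z(C)$ is therefore the Weil index of $\psi\circ\mc Q_C$ times
$|\det\langle\,,\rangle|^{-1/2}$, up to a constant depending only on the measure.

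The space $\Hom(X,V)$ is a vector space over $K$, and
$\langle x_1\beta,x_2\rangle=-\langle x_1,x_2\beta\rangle$. So $\mc Q_C$ is the trace from $K_0$ to
$F$ of a hermitian form for $K/K_0$. The hermitian forms for $Z$ and for $0$ differ by the
$K$-linear map $1-\beta^{-1}A$, whose determinant is $R(\beta)$. This gives the absolute value.
Multiplying a hermitian line by $c\in K_0^\times$ multiplies its Weil index by $\omega(c)$.
Diagonalizing both forms gives the sign.
\end{proof}

\begin{thm}\label{thm:eps}
Let $\beta$ be admissible and let $\tau$ be as in Lemma \ref{lem:S}(b). Assume \eqref{eq:H}, and
that $t$ is not a slope of $\phi$. Then
\[
W(\phi,\tau)=\omega(R(\beta))\qquad\text{and}\qquad
\sum\nolimits_i\max(s_i-t,0)=-\val R(\beta).
\]
\end{thm}
\begin{proof}
Divide the integral of Proposition \ref{prop:loc} into cosets $Y_0+\mf d$, where $Y_0=C^{-1}$ is a
homothety and $\mf d=\{D\in\mf z:\val D>\val Y_0+T/2\}$. The terms of $\mc Q_C$ have valuation at
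least $-2\delta$ on $\mf X_C$. By the same estimate,
\begin{equation}\label{eq:const}
\Gamma_Z(C_1)=\Gamma_Z(C)\qquad\text{if }\val(C_1-C)>\val C+2\delta,
\end{equation}
and likewise for $\Gamma_0$. In particular both are constant on the coset. On the other hand
$f(Y_0+D)=f(Y_0)\psi(\ell_C(D))$ for $D\in\mf d$. So the coset contributes to $I(s,\pi)$ or
$I(s,\pi^\circ)$ only if $\val\ell_C\geq\val C-T/2$.

In that case Lemma \ref{lem:S}(a) gives $C_1\in\mc S$ with
\[
\val(C_1-C)\geq\val C+t-T/2>\val C+2\delta .
\]
By \eqref{eq:const} and Lemma \ref{lem:Gauss}, $I(s,\pi)=\lambda I(s,\pi^\circ)$ with
$\lambda=\omega(R(\beta))|R(\beta)|_K^{-1/2}$. Now compare signs and absolute values in
\eqref{eq:lambda}.
\end{proof}

\begin{cor}\label{cor:mult}
Let $r>0$. The multiplicity of $r$ as a slope of $\phi$ is the number of eigenvalues of $A$ of
valuation $-r$. So $d(\phi)<r$ if and only if the endomorphism $\bar A$ of $\gr V$, of degree $-r$,
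is nilpotent.
\end{cor}
\begin{proof}
Let $-a_1,\dots,-a_{2n}$ be the valuations of the eigenvalues of $A$. All $a_j$ and all $s_i$ are
at most $r$. Take an admissible $\beta$ with $t<r$ so close to $r$ that no $a_j$ or $s_i$ lies in
$[t,r)$ and that $\delta:=2n(r-t)<r/6$.

On $\Hom(X,V)\cong V\otimes K$ we have $\mc L=\beta-A$. Its determinant has valuation
$-\sum_j\max(t,a_j)\leq-2nt$, and its adjugate has valuation at least $-(2n-1)r$. Hence
$\val\mc L^{-1}\geq r-\delta$, and \eqref{eq:H} holds. Theorem \ref{thm:eps} gives
$\sum_i\max(s_i-t,0)=\sum_j\max(a_j-t,0)$. Divide by $r-t$.
\end{proof}

\subsection{The nilpotent case} \

\begin{prop}\label{prop:nil}
Suppose that $r>0$ and that $\bar A$ is nilpotent. Then $p=2$, and $2hr$ is an odd integer for some
$h\in\{1,\dots,n\}$. Moreover there is an admissible $\beta$ of valuation $-r$ and degree at most
$2h$ with $\omega(R(\beta))=-1$.
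\end{prop}
\begin{proof}
The space $V$ carries a quadratic form $\bq$ and an alternating form $\ba$:
\[
\bq(e)=e^\top JZe,\ \ \ba=J\quad\text{(type C)},\qquad
\bq(e)=e^\top He,\ \ \ba=\Xi\quad\text{(type D)}.
\]
The polar form of $\bq$ is $\Xi$ in type C and $J$ in type D. A bar denotes the induced form on
$\gr V$, of degree $-r$ if the form involves $Z$ and of degree 0 otherwise.

\textbf{Step 1:} the sign depends only on $\bar\bq$ and $\bar\ba$.\\
Let $\beta$ be admissible of valuation $-r$. As $\bar A$ is nilpotent, \eqref{eq:H} holds with
$\delta=0$ and $R(\beta)$ is a unit. So $\omega(R(\beta))=\Gamma_Z(C)/\Gamma_0(C)$ for
$0\neq C\in\mc S$. One of $C$ and $\beta C$ is symmetric and the other is alternating. Hence, in a
splitting basis of $V$, $\mc Q_C(x)$ is a linear function of the coefficients of $\bq$ and $\ba$.
For $x\in\mf X_C$, a change of coefficients which preserves $\bar\bq$ and $\bar\ba$ changes
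$\mc Q_C(x)$ by an element of $\mf p$. The proof of Lemma \ref{lem:Gauss} uses only the forms, and
not $\pi$. We may therefore compute $\omega(R(\beta))$ with any lifts of $\bar\bq$ and $\bar\ba$.

\textbf{Step 2:} removal of isotropic vectors.\\
Suppose that $e\neq0$ is homogeneous with $\bar Ae=0$ and $\bar\bq(e)=0$. Then $\bar J(e,e)=0$, and
both forms descend to $e^\perp/e$, where $\perp$ refers to $\bar J$. Repeat this as long as
possible. We obtain an isotropic flag and a subquotient $\bar V_0$ in which $\bar\bq$ vanishes on
no nonzero homogeneous vector of $\ker\bar A$.

The character by which $G_{y,r}/G_{y,r+}$ acts on $v$ is given by $\bar\bq$ in type C and by
$\bar\ba$ in type D. Suppose that this form is zero on $\bar V_0$. Then a cocharacter of the
reductive quotient of $G_{y,0}$ which splits the flag contracts the form to zero. So the character
is degenerate. Since $r=d(\pi)$, this contradicts \cite[\S4 and Theorem 5.2]{MP1}.

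Hence $\bar V_0\neq0$, and in type D also $\bar A\neq0$ on $\bar V_0$. If $p$ were odd, $\bar\bq$
would vanish on $\ker\bar A$ in type C, and on $\ker\bar A\cap\mathrm{im}\,\bar A$ in type D. So
$p=2$.

\textbf{Step 3:} the structure of $\bar V_0$.\\
Now $\bar J$ and $\bar\Xi$ are both alternating, so $\bar J(\bar A^ie,e)=0$ for all $e$ and $i$. Let
$m$ be the order of nilpotency of $\bar A$ on $\bar V_0$. In type D we have $m\geq2$. Choose
homogeneous $e,e'\in\bar V_0$ with $\bar J(\bar A^{m-1}e,e')=1$. Under $\bar A$ they generate
totally isotropic subspaces which are in duality. Put $e_i=\bar A^{m-i}e$ for $1\leq i\leq m$, and
let $(e_i')$ be the dual basis of the second subspace.

The vectors $e_1$ and $e'_m$ lie in $\ker\bar A$, and $\bar\bq$ is additive on their span. The
homogeneous squares in $\gr F$ are the elements of even degree. By Step 2, $\bar\bq(e_1)$ and
$\bar\bq(e'_m)$ are therefore nonzero and have degrees of opposite parity. So $\bar\bq$ takes every
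homogeneous value on this span. If the orthogonal complement of all the $e_i,e_i'$ were nonzero, it
would contain a nonzero homogeneous vector of $\ker\bar A$. Adding a multiple of $e_1$ or $e'_m$
would make that vector isotropic. Hence the $e_i,e_i'$ form a basis of $\bar V_0$.

Let $D=\mathrm{diag}(c_i)$ and $D'=\mathrm{diag}(c'_i)$, where $c_i,c_i'\in F$ lift $\bar\bq(e_i)$
and $\bar\bq(e'_i)$. Put $\nu=1$ in type C and $\nu=0$ in type D, and $h=m-1+\nu$. Then
$1\leq h\leq n$. The degrees of $e_1$ and $e'_m$ add up to $-(m-1)r$, so $\val(c_1c'_m)=-2hr$. We
have just seen that this integer is odd.

\textbf{Step 4:} computation of $R(\beta)$.\\
Extend the basis to a homogeneous basis of $\gr V$ adapted to the flag and its orthogonal flag.
Lift the coefficients of the forms, lifting 0 to 0. The lifted $A$ is block triangular, with zero
diagonal blocks apart from the block of $\bar V_0$. So only that block contributes to $R(\beta)$.
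Let $N$ be the upper triangular nilpotent Jordan block of size $m$. On $\bar V_0$ we use the lifts
\begin{align*}
J&=\mat01{-1}0,&\Xi&=\mat{2D}{N^\top}N{2D'}&&\text{(type C)},\\
J&=\mat{2D}11{2D'},&\Xi&=\mat0{N^\top}{-N}0&&\text{(type D)}.
\end{align*}
With $z=\beta^{-1}$ we get $R(\beta)=\det(J-z\Xi)/\det J=\Delta(z)/\Delta(0)$, where
\[
\Delta(z)=\det\big(1\pm4z^{2\nu}(1-zN^\top)^{-1}D(1+zN)^{-1}D'\big).
\]
The maps $zN$, $z^\nu D$ and $z^\nu D'$ have valuation at least 0. Hence
\[
\Delta(z)\equiv1+4\sum\nolimits_{i\leq j}c_ic'_j\,z^{2(j-i+\nu)}\pmod{4\mf p_K}.
\]
It follows that
\begin{equation}\label{eq:R}
R(\beta)\equiv1+4\sum\nolimits_{i=1}^hb_i\beta^{-2i}\pmod{4\mf p_{K_0}},
\end{equation}
where the $b_i\in F$ do not depend on $\beta$, $\val b_i\geq-2ir$ and $b_h=c_1c'_m$.

\textbf{Step 5:} the choice of $\beta$.\\
Write $2r=a/j$ in lowest terms. Since $2hr$ is odd, $a$ is odd and $h=jl$ with $l$ odd. Let
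$\Psi\in k_F[\mathsf X]$ be the reduction of $\sum_{i=1}^lb_{ij}\varpi^{ai}\mathsf X^i$. It has
degree $l$ and no constant term. Let $\bar b$ be its leading coefficient, and choose $c\in k_F$
with $\tr_{k_F/\mathbb F_2}(\bar bc)=1$. The sum of $\Psi$ over the $l$ distinct roots of
$\mathsf X^l-c$ is $l\bar bc=\bar bc$. So some root $\zeta$ satisfies
$\tr_{k_F(\zeta)/\mathbb F_2}\Psi(\zeta)=1$.

Lift $\zeta$ to a root of unity of odd order and define $\beta$ by $\beta^{-2j}=\zeta\varpi^a$. As
$a$ is prime to $2j$, the field $K=F[\beta]$ is totally ramified of degree $2j$ over $F(\zeta)$.
Acting on $X=K$, the element $\beta$ is admissible, of valuation $-r$ and degree at most $2h$. The
sum in \eqref{eq:R} reduces to $\Psi(\zeta)$. So $\sqrt{R(\beta)}$ generates the unramified
quadratic extension of $K_0$. The normalized valuation of $\beta^2$ in $K_0$ is the odd number
$-a$. Hence the Hilbert symbol $(R(\beta),\beta^2)_{K_0}=\omega(R(\beta))$ equals $-1$.
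\end{proof}

\subsection{The depth formula} \

\begin{thm}\label{thm:CD}
Let $G$ have type C or D, and let $\pi$ be an irreducible smooth representation of $G$ with
parameter $\phi$. Then
\[
d(\pi)=\max\big(\{d(\phi)\}\cup\{d(\tau):W(\phi,\tau)=-1\}\big),
\]
where $\tau$ runs through the irreducible symplectic representations of $\mathbf W_F$. The maximum
is the same if one requires $\dim\tau\leq2n$. If $d(\pi)\neq d(\phi)$, then $p=2$ and
$2h\,d(\pi)$ is an odd integer for some $h\in\{1,\dots,n\}$.
\end{thm}
\begin{proof}
Use the notation of Theorem \ref{thm:Art}(a). We have $d(\pi)=\max(d(\rho),d(\pi_1))$ by
\cite[Theorem 5.2]{MP2}, and $d(\rho)=d(\phi_\rho)$ by \cite{ABPS}. In view of \eqref{eq:hyp} we
may assume that $\pi$ is square-integrable and $G\neq1$.

By Corollary \ref{cor:stab}, every element of the set on the right is at most $r=d(\pi)$. If
$d(\phi)=r$ we are done. Otherwise $\bar A$ is nilpotent, by Corollary \ref{cor:mult}. Take
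$\beta$ from Proposition \ref{prop:nil} and $\tau$ from Lemma \ref{lem:S}(b). Then
$\dim\tau\leq2n$, condition \eqref{eq:H} holds with $\delta=0$, and $d(\tau)=r$ is not a slope of
$\phi$. Theorem \ref{thm:eps} gives $W(\phi,\tau)=-1$.
\end{proof}

\begin{ex}
Let $p=2$ and let $\pi$ be a simple supercuspidal representation of $\Sp_{2n}(F)$. Then
$d(\pi)=1/(2n)$, whereas $d(\phi)=1/(2n+1)$ by \cite{HeOi}. So the maximum is attained at a $\tau$
of depth $1/(2n)$. The dimension of such a $\tau$ is divisible by $2n$, which shows that the bound
$2n$ is optimal in type C. For $n=1$ and $F=\Q_2$ these are the depths $1/2$ and $1/3$ found in
\cite{ABPS}.

For $n=1$ and any $\pi$, write $\phi\oplus1=\rho\otimes\rho^\vee$ with $\dim\rho=2$. Then
$W(\phi,\tau)=\epsilon(\frac12,\rho\otimes\rho^\vee\otimes\tau)$ is the sign that governs trilinear
forms in the work of Prasad \cite{Pra}.
\end{ex}

\section{The local Langlands correspondence for $\SO_{2n+1}(F)$}

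\subsection{The statement of the correspondence} \

Now $G$ has type B. Besides Theorem \ref{thm:Art} we need the character identity that defines its
L-packets $\Pi_\phi$. Let $M=\GL_{2n}(F)$, let $\theta$ be its pinned outer involution and put
$M^+=M\rtimes\langle\theta\rangle$. The coset $M\theta$ can be identified with the set of
nondegenerate bilinear forms on $F^{2n}$. Then $\theta$ is an alternating form, with centralizer
$S=\Sp_{2n}(F)$. For tempered $\phi$, let $\pi^M_\phi$ be the representation of $M$ with parameter
$\phi$, extended to $M^+$ by the Whittaker normalization.

The norm map is a bijection between the strongly regular stable classes in $M\theta$ and in $G$,
and the transfer factor is 1. Suppose that $f\in C_c^\infty(G)$ is a transfer of
$\tilde f\in C_c^\infty(M\theta)$. For an elliptic stable class in $G$ we then have
\begin{equation}\label{eq:transfer}
\sum\nolimits_\gamma O_\gamma(f)=\sum\nolimits_{\tilde\gamma}O_{\tilde\gamma}(\tilde f).
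\end{equation}
The sums run over the conjugacy classes in the two matching stable classes, and all centralizers
have volume 1. No power of $|2|$ appears in this normalization: the factor $|2|^n$ in the twisted
Weyl discriminant is the Jacobian of the norm map on the torus.

\begin{thm}[{\cite[\S2.1 and Theorem 2.2.1]{Art}}]\label{thm:char}
For tempered $\phi$ and strongly regular $\tilde\gamma$ with norm $\gamma$,
\[
\Theta_{\pi^M_\phi}(\tilde\gamma)=\sum\nolimits_{\pi\in\Pi_\phi}\Theta_\pi(\gamma).
\]
A function $f$ is a transfer of $\tilde f$ if and only if
$\tr\pi^M_\phi(\tilde f)=\sum_{\pi\in\Pi_\phi}\tr\pi(f)$ for all tempered $\phi$.
\end{thm}

\subsection{An inequality between depths} \

\begin{prop}\label{prop:ineq}
If $\pi$ is tempered, then $d(\phi)\leq d(\pi)$.
\end{prop}
\begin{proof}
Consider $t=a/k>d(\pi)$, where $k>1$ is prime to $2p$, $a$ is even and prime to $k$, and $t$ is not
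a slope of $\phi$. Such $t$ come arbitrarily close to $d(\pi)$, so it suffices to show
$d(\phi)\leq t$. Let $K=F(\varpi^{1/k})$, let $\chi$ be a unitary character of $K^\times$ of level
$a$, and let $\tau$ be the induced representation of $\mathbf W_F$. It is irreducible of depth $t$.

On wild inertia $\tau$ is a sum of characters $\chi_1,\dots,\chi_k$, whose leading terms differ by
the $k$-th roots of unity. No two distinct $k$-th roots of unity add up to zero in $\bar k_F$. So
$\chi_i\chi_j$ has slope $t$ for $i\neq j$. From $(1+z)^2=1+2z+z^2$ we see that $\chi_i^2$ has
slope
\[
t'=\max(t/2,\ t-\val2).
\]
Here we use that $a$ is even and that $t\neq2\val2$. Thus $\Sym^2\tau$ has no inertia invariants,
and \eqref{eq:cond} gives $|\gamma(0,\pi)|^2=q^{b+k\sum_i\max(s_i-t,0)}$, where
\[
b=\Big(2nk+\frac{k(k-1)}2\Big)(1+t)+k(1+t').
\]
We must therefore prove $|\gamma(0,\pi)|^2\leq q^b$.

Choose $y,v,Z$ and $\beta,u$ as in \eqref{eq:v} and \eqref{eq:u}, with unit vectors $u$ and $v$.
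After conjugation, the norms on $V$ and $X$ are split by the standard bases. The values on the
basis of $V$ are then $\pm y_1,\dots,\pm y_n,0$, with sum zero. The matrix $J_0=H^\top-H$ is
alternating, and the form of Lemma \ref{lem:comm} is
\[
B=B_0-2\tr(x'^\top Hx\beta),\qquad B_0(x,x')=\tr\big(x'^\top(\Xi x-J_0x\beta)\big).
\]
The matrix $\Xi-\mathsf XJ_0$ over $F[\mathsf X]$ is alternating of odd size. So it kills a column
vector $\sum_iw_i\mathsf X^i$ with coprime entries. The map
$\lambda\mapsto\sum_iw_i\lambda\beta^i$ on row vectors is injective, and its image lies in the
kernel of $B_0$. Hence both kernels of $B_0$ have dimension at least $k$.

Choose a decomposition $\Hom(X,V)=E_0\oplus E_1$ that splits the norm, with $E_0$ of dimension $k$
inside the kernel. Define a new norm by
\[
\mu(x_0+x_1)=\min(\val x_0-t'/2,\ \val x_1-t/2).
\]
Define $\mu'$ on $\Hom(X^*,V)$ in the same way. As $\val2-t\geq-t'$, we have
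$\val B(x,x')\geq\mu(x)+\mu'(x')$. For $c\in\R$ put
\begin{align*}
\Omega_c&=\{\bm(x,Y):\mu(x)>c,\ \val Y>t/2+2c\},\\
\Omega'_c&=\{\bn(x',Y'):\mu'(x')>-c,\ \val Y'>t/2-2c\}.
\end{align*}
Since $t'\geq t/2$, we have $2\val x>t/2+2c$ on $\Omega_c$ and $2\val x'>t/2-2c$ on $\Omega'_c$. So
Lemma \ref{lem:comm} applies to $\Omega_c'\times\Omega_c$ with $T=t$, and $\mathbf p$ fixes
$u\otimes v$. The modulus character is trivial on $\mathbf p$, so the map
$\bm\mapsto\bn\bm\mathbf p^{-1}$ preserves measure. Therefore
\[
(\mc J(0)\Phi_{\Omega_c})(\bn^{-1})=\vol(\Omega_c)\,u\otimes v\qquad(\bn\in\Omega'_c).
\]
Compute the $L^2$-norms in the two induced representations by integration over $\bar U$ and $U$.
Then the two standard operators are adjoint, and Theorem \ref{thm:Art}(b) gives
\begin{equation}\label{eq:Planch}
|\gamma(0,\pi)|^{-2}=\frac{\|\mc J(0)\Phi_{\Omega_c}\|^2}{\|\Phi_{\Omega_c}\|^2}
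\geq\vol(\Omega_c)\vol(\Omega_c').
\end{equation}

In the coordinates $(x,Y+x^\top Hx)$ the set $\Omega_c$ is a lattice, and similarly for
$\Omega'_c$. Let a norm have a splitting basis $(e_i)$ which spans a lattice of volume 1. Then
$-\log_q\vol\{\val>c\}=\sum_i(\lfloor c-\val e_i\rfloor+1)$. Average this over $c\in[0,1]$ for the
four lattices. The terms $\pm c$ cancel. For the original norms the sums $\sum_i\val e_i$ cancel
too, because the norms on $X$ and $X^*$ are dual and the values on $V$ add up to zero. What remains
is $\dim U$ plus the total shift of the norms:
\[
\int_0^1-\log_q\big(\vol(\Omega_c)\vol(\Omega'_c)\big)\,dc
=\dim U+2nkt+kt'+\frac{k(k-1)}2\,t=b .
\]
So for some $c$ the right-hand side of \eqref{eq:Planch} is at least $q^{-b}$.
\end{proof}

\subsection{Counting the discrete series} \

Normalize the Haar measures on $G$ and $S$ so that the Steinberg representations have formal degree
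1. We write $\deg\pi$ for the formal degree, and put $\deg\pi=0$ if $\pi$ is tempered but not
square-integrable.

Let $X_0$ be an elliptic regular element of the Lie algebra of $G$ or $S$, and put
$\gamma_j=\exp(\varpi^{2j}X_0)$. For large $j$ the orbital integral $O_{\gamma_j}(f)$ is a
polynomial in $q^j$, with constant term $(-1)^nf(1)$ \cite{HC,Rog}. By descent to $S$, the constant
term of $O_{\gamma_j\theta}(\tilde f)$ is $(-1)^nO_\theta(\tilde f)$. For a tempered representation
$\pi$ of $G$, the constant term of $\Theta_\pi(\gamma_j)$ is $(-1)^n\deg\pi$ \cite{HC,Rog,Clo}.

Fix a rational number $r>0$. The extended building of $M$ is the space of norms on $F^{2n}$. Its
$\theta$-fixed points are the self-dual norms, and they form the building of $S$, also when $p=2$
\cite{BrTi}. Triangulate the buildings of $G$ and $M$, invariantly under $G$ and $M^+$. We do this
so that stabilizers fix simplices pointwise and the Moy--Prasad groups of level $r+$ are constant
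on each open simplex $\mc F$. Let $e(\mc K)$ be the idempotent of a compact open subgroup $\mc K$.
For $L=G$ or $S$ put
\[
f^L_r=\sum_{\mc F}\frac{(-1)^{\dim\mc F}}{\vol(L_{\mc F})}\,e(L_{\mc F,r+}),\qquad
\tilde f_r=\sum_{\mc F}\frac{(-1)^{\dim\mc F}}{\vol(S_{\mc F})}\,e(M_{\mc F,r+})\,\theta .
\]
Here $L_{\mc F}$ is the stabilizer of $\mc F$. The first sum runs over the $L$-orbits of simplices
in the building of $L$, and the second over the $S$-orbits in the building of $S$. Put
$m_L(r)=f^L_r(1)$.

\begin{lem}\label{lem:mass}
\begin{enumerate}[\rm(a)]
\item For fixed $n$ and $r$, the numbers $m_G(r)$ and $m_S(r)$ are the values at $q$ of rational
functions that do not depend on $F$.
\item $O_\theta(\tilde f_r)=m_S(r)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The orbits have representatives in a closed alcove, whose triangulation can be chosen
independently of $F$. The volumes of $L_{\mc F}$ and $L_{\mc F,r+}$, divided by that of an Iwahori
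subgroup, are rational functions of $q$ determined by the root datum. So is the volume of the
Iwahori subgroup, by the formula for the formal degree of the Steinberg representation.

(b) Let $\mc K=M_{\mc F,r+}$. The conjugates of $\theta$ in $\mc K\theta$ are the alternating forms
$\theta'$ with $\val(\theta'-\theta)>r$. Every alternating form of valuation $\geq c$ can be
written as $\theta(z\,\cdot,\cdot)+\theta(\cdot,z\,\cdot)$ with $\val z\geq c$: use its upper
triangular part. By successive approximation the forms $\theta'$ make up one $\mc K$-orbit. Hence
\[
O_\theta(e(\mc K)\theta)=\vol(\mc K\cap S)^{-1}=\vol(S_{\mc F,r+})^{-1}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:trace}
Let $\pi$ and $\phi$ be tempered. Then
\[
\tr\pi(f^G_r)=\begin{cases}\deg\pi&d(\pi)\leq r,\\0&d(\pi)>r,\end{cases}\qquad
\tr\pi^M_\phi(\tilde f_r)=
\begin{cases}\sum_{\pi'\in\Pi_\phi}\deg\pi'&d(\phi)\leq r,\\0&d(\phi)>r.\end{cases}
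\]
\end{lem}
\begin{proof}
Let $E$ be the space of $\pi^M_\phi$, and $E_{\mc F}$ the subspace fixed by $M_{\mc F,r+}$. By
\cite{ABPS} the depth of $E$ is $d(\phi)$. If $d(\phi)>r$, all $E_{\mc F}$ vanish.

Let $d(\phi)\leq r$. Then the chain complex of the building with coefficients $E_{\mc F}$ is a
resolution of $E$. This is due to Schneider and Stuhler \cite{ScSt} for integral $r$, and to
Bestvina and Savin \cite{BeSa} for rational $r$. It is a finite resolution by finitely generated
projective smooth $M^+$-modules. Its Hattori--Stallings class in the cocentre of the Hecke algebra
depends only on $E$. On $M\theta$ that class is represented, up to complex conjugation, by
\[
f_E=\sum\nolimits_{\mc F}(-1)^{\dim\mc F}\vol(M_{\mc F})^{-1}\chi_{\mc F}.
\]
The sum is over the $M$-orbits of simplices, and $\chi_{\mc F}$ is the character of $E_{\mc F}$ on
the stabilizer of $\mc F$, extended by zero. Thus the orbital integrals of $f_E$ do not change when
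$r$ is increased.

Unfolding the orbital integrals gives $O_\theta(f_E)=\tr\pi^M_\phi(\tilde f_r)$. For
$\tilde\gamma=\gamma_j\theta$ it gives
\[
O_{\tilde\gamma}(f_E)=\sum\nolimits_{\tilde\gamma\mc F=\mc F}(-1)^{\dim\mc F}
\tr(\tilde\gamma\mid E_{\mc F}).
\]
The fixed set of $\tilde\gamma$ is nonempty, compact and convex. As the character of $E$ is locally
constant near $\tilde\gamma$, all these traces equal $\Theta_E(\tilde\gamma)$ once $r$ is large. So
$O_{\tilde\gamma}(f_E)=\Theta_E(\tilde\gamma)$. Taking constant terms, we find that
$\tr\pi^M_\phi(\tilde f_r)$ is $(-1)^n$ times the constant term of $\Theta_E(\gamma_j\theta)$.

The norm of $\gamma_j\theta$ is $\exp(\varpi^{2j}X_1)$, where $X_1$ in the Lie algebra of $G$ has
the same nonzero eigenvalues as $2X_0$. So the second formula follows from Theorem \ref{thm:char}.
The first formula is proved in the same way, with $G$ in place of $M$ and $S$, and 1 in place of
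$\theta$.
\end{proof}

\begin{prop}\label{prop:count}
With sums over the square-integrable representations of $G$,
\[
\sum_{d(\pi)\leq r}(\deg\pi)^2=m_G(r),\qquad\sum_{d(\phi_\pi)\leq r}(\deg\pi)^2=2\,m_S(r).
\]
\end{prop}
\begin{proof}
The first equality follows from Lemma \ref{lem:trace} and the Plancherel formula for $f^G_r$.

The second sum is finite, since $\mathbf W_F$ has finitely many self-dual irreducible
representations of bounded dimension and depth. Let $f_\pi$ be a pseudo-coefficient of $\pi$, and
put $f=\sum_{d(\phi_\pi)\leq r}(\deg\pi)f_\pi$. Then $f(1)$ is the second sum. By Lemma
\ref{lem:trace} and Theorem \ref{thm:char}, $f$ is a transfer of $\tilde f_r$.

Take $X_0$ in the Lie algebra of $S$ with irreducible characteristic polynomial. Its centralizer is
the norm-one torus of a quadratic extension of fields, whose $H^1$ has order 2. So the stable class
of $\gamma_j\theta$ consists of two conjugacy classes, coming from the two classes in the stable
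class of $X_0$. The stable class of its norm is a single conjugacy class, because the nontrivial
cohomology class corresponds to the non-split form of $G$. Comparing constant terms in
\eqref{eq:transfer} gives $f(1)=2\,O_\theta(\tilde f_r)$. Now apply Lemma \ref{lem:mass}(b).
\end{proof}

\subsection{Depth preservation} \

\begin{thm}\label{thm:B}
Let $F$ be any finite extension of $\Q_p$, where $p=2$ is allowed. Every irreducible smooth
representation $\pi$ of the split group $\SO_{2n+1}(F)$, with parameter $\phi$, satisfies
$d(\pi)=d(\phi)$.
\end{thm}
\begin{proof}
As in the proof of Theorem \ref{thm:CD}, we may assume that $\pi$ is square-integrable. Let $r>0$
be rational. By Proposition \ref{prop:ineq}, every term of the first sum in Proposition
\ref{prop:count} occurs in the second.

Over $\Q_\ell$, with $\ell$ a sufficiently large prime, every tempered representation satisfies
$d(\pi)\leq d(\phi)$ \cite[Corollary 10.6.4]{GaVa}. So over these fields the two sums coincide, and
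$m_G(r)=2m_S(r)$. By Lemma \ref{lem:mass}(a) this is an equality of rational functions at
infinitely many values of $q$. Hence it holds for every $F$.

All terms are positive, so the two sums over $F$ have the same terms. In other words,
$d(\phi)\leq r$ implies $d(\pi)\leq r$. Letting $r$ decrease to $d(\phi)$ gives
$d(\pi)\leq d(\phi)$.
\end{proof}

Theorems \ref{thm:CD} and \ref{thm:B} together give the following.

\begin{cor}
Let $G$ have type B, C or D, over any $p$-adic field. All members of an L-packet have the same
depth. We have $d(\phi)\leq d(\pi)$, with equality if $p$ is odd or if the denominator of $d(\pi)$
is odd.
\end{cor}

\end{document}
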